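\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\Pp}{\mathsf P}
\newcommand{\F}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\mathrm d}
\DeclareMathOperator{\av}{av}

\title{\textbf{Lipschitz probability kernels and the Naor--Rabani extension conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Lipschitz map on $N$ points of a metric space can be extended by averaging its values against a probability kernel. Naor and Rabani conjectured that an extension exists whose Lipschitz constant is larger by a factor $O((\log N)^{1/p-1/q})$, provided that the domain has Markov type $p$ and the target is uniformly convex of power type $q$.

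We prove this bound when the domain is an arbitrary metric space ($p=1$) or a Banach space that is uniformly smooth of power type $p$. In particular it holds from $L_p$ to $L_q$ for $1\le p\le2\le q<\infty$. The result covers H\"older maps, and $\log N$ can be replaced by the doubling dimension. The main tool is an estimate of the form ``Poincar\'e constant times Fisher information'', applied along a chain of partitions of the simplex's index set that minimizes a penalized entropy.

Finally, we show that the conjecture is false in full generality. For every $\varepsilon>0$ there is a metric space with Markov type $p$ for all $p<2$ on which extension into Hilbert space costs a factor of order at least $(\log N)^{1/2-\varepsilon}$.

\medskip
\noindent\emph{Key words and phrases.} Probability kernel, Lipschitz extension, Markov type, uniform convexity, Fisher information, Poincar\'e inequality.

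\noindent\emph{Mathematics subject classification.} 46B85, 46B09, 60G42, 54C20.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem and main contributions}

Let $(\X,d)$ be a metric space, $S\subset\X$ a finite set and $\Y$ a real Banach space. Fix $\alpha\in(0,1]$ and a map $f:S\to\Y$ with $\|f(y)-f(y')\|\le d(y,y')^\alpha$ for all $y,y'\in S$. Suppose that $\mu(\cdot|x)$, $x\in\X$, are probability measures on $S$, with $\mu(\cdot|y)=\delta_y$ for $y\in S$. Then $F(x):=\int f(y)\,\mu(\ud y|x)$ extends $f$. We look for a kernel such that
\begin{equation}\label{problem}
\Big\|\int f\,\ud\mu(\cdot|x_1)-\int f\,\ud\mu(\cdot|x_2)\Big\|\le K\,d(x_1,x_2)^\alpha\qquad\forall\,x_1,x_2\in\X,
\end{equation}
with $K$ as small as possible. We write $e_N(\X,\Y)$ for the infimum of those $K$ such that every $1$-Lipschitz map from at most $N$ points of $\X$ into $\Y$ has a $K$-Lipschitz extension to $\X$.

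Following Ball \cite{Ball}, $\X$ has \emph{Markov type} $p$ if there is a constant $M$ such that
\[
\E\,d(g(X_t),g(X_0))^p\le M^p\,t\;\E\,d(g(X_1),g(X_0))^p
\]
for every stationary reversible Markov chain $(X_t)$ on a finite set, every map $g$ from that set into $\X$, and every $t\in\mathbb N$. Naor and Rabani \cite{NR} proposed a quantitative version of Ball's extension theorem. For uniformly convex targets it can be stated as follows: if $\X$ has Markov type $p$ and $\Y$ has modulus of convexity of power type $q\ge p$, then
\begin{equation}\label{conj}
e_N(\X,\Y)\le C(\X,\Y)\,(\log N)^{\frac1p-\frac1q}.
\end{equation}

We make three contributions. First, we prove \eqref{conj} for arbitrary metric spaces (with $p=1$), for Banach spaces with modulus of smoothness of power type $p$, and for the snowflakes of both. We do so in a stronger form, with the doubling dimension of $S$ in place of $\log N$ (Theorem \ref{main}). Second, we disprove \eqref{conj} for every $p\in(1,2)$, already for $\Y=\ell_2$ (Theorem \ref{counter}). Third, we prove the martingale inequality on which the positive result rests: a martingale with $N$ terminal values in a space of power type $q$ satisfies the cotype $2$ inequality with constant $O((\log N)^{1/2-1/q})$ (Theorem \ref{mart}).

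\subsection{Basic motivations from Banach space theory}

Maurey \cite{Mau} proved that an operator from a subspace of a space of type $2$ into a space of cotype $2$ extends to the whole space. K\"onig, Retherford and Tomczak-Jaegermann \cite{KRT} proved a finite-dimensional version for type $p$ and cotype $q$, with a loss of order $n^{1/p-1/q}$ on subspaces of dimension $n$. Behind it is the fact that the type $2$ and cotype $2$ constants of an $n$-dimensional space can be computed with $n$ vectors \cite{TJ}. The nonlinear counterpart of Maurey's theorem is due to Ball \cite{Ball}; see also \cite{NPSS,MN13}. Inequality \eqref{conj} is the expected counterpart of \cite{KRT}, with $\log N$ playing the role of the dimension. As explained in \cite{NR}, special cases of it go back to questions of Johnson and Lindenstrauss \cite{JL} and of Johnson, Lindenstrauss and Schechtman \cite{JLS}.

The closest earlier results known to us are the following. For every metric space, $e_N(\X,\ell_2)=O(\sqrt{\log N})$ \cite{JL}, and the same holds for targets of power type $2$ \cite{MN06}. Marcus and Pisier \cite{MP} proved $e_N(L_p,\ell_2)=O((\log N)^{1/p-1/2})$ for $1<p<2$, using $p$-stable processes. For arbitrary Banach targets, Lee and Naor \cite{LN} obtained the bound $O(\log N/\log\log N)$ in general, $O((\log N)^{1/p})$ when $\X=L_p$ with $1<p\le2$, and $O(n)$ for sets of doubling dimension $n$. To our knowledge, no gain of the predicted factor $(\log N)^{-1/q}$ was available for $2<q<\infty$.

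\subsection{Methods and related ideas}

\begin{itemize}
\item[a)] \emph{Poincar\'e constants and Fisher information.} Our starting point is the method of Dolera and Mainini \cite{DM}. They move a probability measure along a segment, write the derivative of an average as a covariance with the score, and bound it by a Poincar\'e constant times the square root of the Fisher information. They assume a Poincar\'e inequality. In our problem no useful one holds, so we produce one by conditioning on suitable partitions, and we apply their estimate on every level (Subsection \ref{sec:approach}).
\item[b)] \emph{Entropy and chaining.} The functional that selects the partitions is a multiscale form of entropy-constrained quantization \cite{CLG}. Paying entropy to obtain pieces with small covariance is also the theme of \cite{Eldan}. The sum over levels is a chaining argument. It is close in spirit to the entropy bounds for convex hulls in \cite{Carl} and to sequential chaining \cite{RST}.
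\item[c)] \emph{Markov chains.} The reduction to reversible chains by the minimax theorem is Ball's \cite{Ball}. The forward--backward decomposition is due to Lyons and Zheng \cite{LZ} and was brought to this subject in \cite{NPSS}. Our counterexample combines graphs of large girth with a substitution across scales, as in the constructions of Laakso \cite{Laakso}. Its snowflakes are embedded by summing over scales, as in \cite{Assouad}.
\end{itemize}

\section{Main results}

\subsection{Extension estimates in terms of smoothness and convexity}

For $2\le q<\infty$, we say that a Banach space is \emph{$q$-convex} with constant $\kappa\ge1$ if
\begin{equation}\label{qconvex}
\Big\|\frac{z+z'}2\Big\|^q+\frac{\|z-z'\|^q}{\kappa^q}\le\frac{\|z\|^q+\|z'\|^q}2\qquad\text{for all }z,z'.
\end{equation}
By convention every Banach space is $\infty$-convex. We write $p'=p/(p-1)$ for the conjugate exponent. Inequality \eqref{qconvex} holds for some $\kappa$ exactly when the modulus of convexity has power type $q$. A space has modulus of smoothness of power type $p$ exactly when its dual is $p'$-convex. See \cite{BCL} for both facts.

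\begin{assumptions}\label{ass}
The target $\Y$ is $q$-convex for some $q\in[2,\infty]$. The domain $\X$ is either an arbitrary metric space, in which case we put $p=1$, or a Banach space whose dual is $p'$-convex for some $p\in(1,2]$.
\end{assumptions}

A metric space $S$ has \emph{doubling dimension at most} $n\ge1$ if each closed ball of $S$ is covered by $2^n$ closed balls of $S$ of half the radius. A set with at most $N\ge2$ points has this property with $n=\log_2N$.

\begin{theorem}\label{main}
Let Assumptions \ref{ass} hold and let $\alpha\in(0,1]$. Let $S\subset\X$ have doubling dimension at most $n$, and let $f:S\to\Y$ satisfy $\|f(y)-f(y')\|\le d(y,y')^\alpha$. Put
\[
K:=C\,n^{\max\{\frac\alpha p-\frac1q,\,0\}},
\]
where $C$ is a suitable constant depending only on $p,q,\alpha$ and on the convexity constants in Assumptions \ref{ass}.
\begin{itemize}
\item[\bf(i)] If $S$ is finite, there is a kernel with $\mu(\cdot|y)=\delta_y$ for $y\in S$ that satisfies \eqref{problem}. In particular, $e_N(\X,\Y)\le C(\log_2 N)^{1/p-1/q}$.
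\item[\bf(ii)] If $S$ is arbitrary and $q<\infty$, then $f$ has an extension $F:\X\to\Y$ with $\|F(x_1)-F(x_2)\|\le K\,d(x_1,x_2)^\alpha$ for all $x_1,x_2\in\X$.
\end{itemize}
\end{theorem}

If $\X$ has Markov type $p$, then $(\X,d^\alpha)$ has Markov type $p/\alpha$. Thus the exponent is the one predicted by \eqref{conj} for H\"older maps as well. When $\alpha/p\le1/q$ we recover the dimension-free extension theorems of \cite{Ball,Naor,NPSS}. By Pisier's renorming theorem \cite{Pisier}, martingale type $p$ of $\X$ and martingale cotype $q$ of $\Y$ are sufficient.

The kernel depends on $f$. For $\alpha=1$ and $q=\infty$ one may take for $f$ the map $y\mapsto\delta_y$ into the Kantorovich--Rubinstein space of $S$. Then {\bf(i)} gives a kernel that is $Cn^{1/p}$-Lipschitz for the Wasserstein distance $\mathcal W_1$.

We do not claim that the exponent is optimal for $q>2$. We also do not treat domains that only have Rademacher type $p$, or targets that only have metric Markov cotype $q$.

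\subsection{A limiting example: Markov type below two}

The smoothness of the domain cannot be replaced by its Markov type.

\begin{theorem}\label{counter}
For every $\varepsilon\in(0,1/2)$ there are a countable metric space $(\X,d)$ and a constant $c>0$ with the following properties.
\begin{itemize}
\item[\bf(i)] For every $\theta\in(0,1)$, the space $(\X,d^\theta)$ admits a bi-Lipschitz embedding into $\ell_2$. Consequently, $\X$ has Markov type $p$ for every $p<2$.
\item[\bf(ii)] For every $N\ge2$, we have $e_N(\X,\ell_2)\ge c\,(\log N)^{\frac12-\varepsilon}$.
\end{itemize}
\end{theorem}

Given $p\in(1,2)$, any $\varepsilon<\min\{1/2,1-1/p\}$ contradicts \eqref{conj} with $q=2$. For Hilbert targets, Markov type $2$ gives a bounded extension constant \cite{Ball}. The theorem shows that Markov type $p<2$ does not lower the exponent $1/2$, which is valid for all metric spaces.

\section{Applications}

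\subsection{Lebesgue spaces and Schatten classes}

For $1<r<\infty$, the space $L_r$ and the Schatten class $\mathcal S_r$ are $\max\{r,2\}$-convex \cite{BCL}. Theorem \ref{main} therefore gives the following.

\begin{corollary}
Let $1\le p\le2\le q<\infty$ and $N\ge2$. Then
\[
e_N(L_p,L_q)\le C_{p,q}(\log N)^{\frac1p-\frac1q},
\]
and either space can be replaced by the corresponding Schatten class. Moreover, $e_N(\X,L_q)\le C_q(\log N)^{1-1/q}$ for every metric space $\X$.
\end{corollary}

For $q=2$ and $\X=L_p$ this is the Marcus--Pisier theorem. For $q>2$ it improves the exponent $1/p$ of \cite{LN}. For example, the bound for $e_N(\ell_2,L_4)$ drops from $(\log N)^{1/2}$ to $(\log N)^{1/4}$.

\subsection{Finite-dimensional domains}

Comparing volumes shows that every subset of an $m$-dimensional normed space has doubling dimension at most $m\log_25$. Hence Theorem \ref{main}-{\bf(ii)} yields a Lipschitz version of the estimate of \cite{KRT} that does not involve the number of points.

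\begin{corollary}
Let Assumptions \ref{ass} hold with $q<\infty$, and let $\X$ be a Banach space. Every $1$-Lipschitz map into $\Y$ from a subset of an $m$-dimensional subspace of $\X$ has a $Cm^{1/p-1/q}$-Lipschitz extension to $\X$.
\end{corollary}

\subsection{H\"older maps into Hilbert space}

Minty \cite{Minty} proved that $\alpha$-H\"older maps into Hilbert space extend from any subset of any metric space when $\alpha\le1/2$. For $\alpha>1/2$, it is shown in \cite{NR} that the loss on $N$ points can be as large as a power of $\log N$. The case $p=1$, $q=2$ of Theorem \ref{main} gives the conjectured upper bound.

\begin{corollary}
Let $\alpha\in(1/2,1]$. An $\alpha$-H\"older map from $N\ge2$ points of a metric space into $\ell_2$ extends to the whole space, with its H\"older constant multiplied by at most $C_\alpha(\log N)^{\alpha-1/2}$.
\end{corollary}

\section{Some further results}

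\subsection{Strong concavity on the simplex: the Poincar\'e--Fisher approach}\label{sec:approach}

Let $\Delta_N\subset\ell_1^N$ be the simplex of probability vectors, $N\ge2$, and let $T:\ell_1^N\to\Y$ be linear with $\|T\|\le1$. Put $v(i):=Te_i$, so that $T\mu=\E_\mu v$. Along a segment $\mu_\lambda=(1+\lambda\beta)\mu$, the Fisher information at $\lambda=0$ is $\E_\mu\beta^2$. Restricted to linear test functions, the estimate of \cite{DM} reads
\begin{equation}\label{PF}
\Big\|\frac{\ud}{\ud\lambda}T\mu_\lambda\Big\|\le\mathcal C[\mu]\,(\E_\mu\beta^2)^{1/2},\qquad
\mathcal C[\mu]^2:=\sup_{z\in\Y^*,\ \|z\|\le1}\mathrm{Var}_\mu\langle z,v\rangle .
\end{equation}
The Fisher information is the second derivative of minus the entropy. So the trivial bound $\mathcal C[\mu]\le1$ shows that the entropy, whose oscillation is $\log N$, is strongly concave with respect to $\|T\cdot\|$.

In general the bound $\mathcal C[\mu]\le1$ cannot be improved. If $\Y$ is $q$-convex, however, a measure with a large constant $\mathcal C$ can be split into two parts so that the average of $\|T\cdot\|^q$ grows substantially compared with the entropy spent. We choose partitions for which no such splitting is profitable. Their cells have small Poincar\'e constants, and this leads to the next result.

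\begin{theorem}\label{concave}
Let $\Y$ be $q$-convex, $q\in[2,\infty]$, and let $T$ be as above. There is a continuous function $\Psi:\Delta_N\to[0,A]$, where $A=C(q,\kappa)(\log N)^{1-2/q}\ge1$, such that
\begin{equation}\label{strong}
\Psi\Big(\frac{\mu+\mu'}2\Big)-\frac{\Psi(\mu)+\Psi(\mu')}2\ge\|T(\mu-\mu')\|^2\qquad\forall\,\mu,\mu'\in\Delta_N.
\end{equation}
\end{theorem}

\subsection{Martingales with few terminal values}

Fix a filtration $(\F_k)_{k\ge1}$. For an integrable $\Y$-valued random variable $\xi$, put $M_0:=0$ and $M_k:=\E[\xi|\F_k]$ for $k\ge1$. Define
\[
Q_s(\xi):=\Big(\sum_{k\ge1}\|M_k-M_{k-1}\|^s\Big)^{1/s},
\]
with a supremum when $s=\infty$. We write $\|\cdot\|_t$ for the norm in $L^t(\Pp)$.

\begin{theorem}\label{mart}
Let $\Y$ be $q$-convex, $q\in[2,\infty]$. Let $s\in[2,\infty)$, $N\ge2$ and $\gamma:=\max\{1/s-1/q,0\}$.
\begin{itemize}
\item[\bf(i)] If $\xi$ takes at most $N$ values, then $\|Q_s(\xi)\|_t\le C(\log N)^\gamma\|\xi\|_t$ for every $t\in(1,\infty)$.
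\item[\bf(ii)] Let $b>1$ and let $(E_j)_{j\in\mathbb Z}$ be disjoint events, only finitely many of which are nonempty. Suppose that $\xi$ vanishes outside their union and that, on each $E_j$, it takes at most $N$ values and satisfies $\|\xi\|\le b^j$. Then
\[
\E\,Q_s(\xi)^s\le C(\log N)^{\gamma s}\sum_jb^{js}\,\Pp(E_j).
\]
\end{itemize}
The constants depend only on $q,\kappa,s$, and on $t$ or $b$ respectively.
\end{theorem}

For a martingale with $\log N$ steps, the case $s=2$, $t=q$ of the bound in {\bf(i)} follows from Pisier's inequality \cite{Pisier} and H\"older's inequality. Here the number of steps is arbitrary. In this sense the theorem is a martingale analogue of \cite{TJ}.

\section{Proofs}

Throughout Subsections \ref{sec:p1}--\ref{sec:p3}, $C$ denotes constants with the dependence allowed in the statement being proved. Lemma \ref{midpoint} in the Appendix and \eqref{qconvex} give, for $q<\infty$ and for every random variable $Y\in L^q$ with values in a finite-dimensional subspace of $\Y$,
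\begin{equation}\label{jensen}
\E\|Y\|^q-\|\E Y\|^q\ge\kappa^{-q}\,\E\|Y-\E Y\|^q.
\end{equation}

\subsection{Optimal partitions: proof of Theorem \ref{concave}}\label{sec:p1}

For a partition $\Pc$ of $\{1,\dots,N\}$, put $H_\mu(\Pc):=-\sum_{B\in\Pc}\mu(B)\log\mu(B)$. Two points $\mu^\pm$ of $\Delta_N$ with midpoint $\mu$ can be written as $\mu^\pm=(1\pm\beta)\mu$, where $|\beta|\le1$ and $\E_\mu\beta=0$. Then $T(\mu^+-\mu^-)=2\,\E_\mu[\beta v]$. Since $(1+x)\log(1+x)+(1-x)\log(1-x)\ge x^2$ on $[-1,1]$,
\begin{equation}\label{fisher}
H_\mu(\Pc)-\frac{H_{\mu^+}(\Pc)+H_{\mu^-}(\Pc)}2\ge\frac12\,\E_\mu\big[\E_\mu[\beta|\Pc]^2\big].
\end{equation}
For $q=\infty$ we take for $\Psi$ eight times the entropy of $\mu$, and \eqref{strong} follows from \eqref{fisher}. For $q=2$ we take $\Psi(\mu)=\kappa^2(1-\|T\mu\|^2)$. From now on, $2<q<\infty$.

\medskip
\noindent\emph{Step 1: the functional.} Let $\mu_B$ denote $\mu$ conditioned on $B$, and put
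\[
D_\mu(\Pc):=1-\sum_{B\in\Pc}\mu(B)\,\|T\mu_B\|^q\in[0,1],
\]
where cells of measure zero are omitted. Each summand is the perspective of a convex function, so $D_\mu(\Pc)$ is concave in $\mu$. It is also continuous in $\mu$, and it does not increase when $\Pc$ is refined.

Let $I\ge1$ be the least integer with $2^I\ge\log N$, and put
\[
c_j:=2^{-j(\frac12+\frac1q)},\qquad w_j:=2^jc_j=2^{j(\frac12-\frac1q)},\qquad W:=\sum_{j=1}^{I+1}w_j\le C(\log N)^{\frac12-\frac1q}.
\]
A \emph{chain} is a sequence of partitions $\Pc_0,\dots,\Pc_{I+1}$, each refining the previous one, such that $\Pc_0$ is trivial and $\Pc_{I+1}$ consists of singletons. Define
\begin{equation}\label{psi0}
\Psi_0(\mu):=\min_{\text{chains}}\Big\{\sum_{j=1}^{I+1}c_jH_\mu(\Pc_j)+\sum_{j=1}^Iw_jD_\mu(\Pc_j)\Big\}.
\end{equation}
There are finitely many chains, so the minimum is attained and $\Psi_0$ is continuous. Taking $\Pc_1,\dots,\Pc_I$ trivial gives $0\le\Psi_0\le\sum_{j\le I}w_j+c_{I+1}\log N\le W$.

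\medskip
\noindent\emph{Step 2: a Poincar\'e inequality on the cells.} Fix a chain that is optimal for $\mu$. We claim that
\begin{equation}\label{poincare}
\mathcal C[\mu_B]\le5\kappa\,2^{-j/q}\qquad\text{for }0\le j\le I,\ B\in\Pc_j,\ \mu(B)>0.
\end{equation}
This is clear for $j=0$. Let $j\ge1$, and let $B'\subset B$ have $a:=\mu_B(B')\in(0,1)$. For every $i\ge j$, replace $\Pc_i$ by its common refinement with the partition into $B'$ and its complement. The result is again a chain.

For $i\ge j$, the entropy $H_\mu(\Pc_i)$ grows by the conditional entropy of $\one_{B'}$ given $\Pc_i$. This is at most its conditional entropy given $\Pc_j$, hence at most $\mu(B)\,a\log(e/a)$. No $D_\mu(\Pc_i)$ grows, and by \eqref{jensen} the term $D_\mu(\Pc_j)$ decreases by at least $\kappa^{-q}\mu(B)\,a\,\|T\mu_{B'}-T\mu_B\|^q$. Since $\sum_{i\ge j}c_i\le4c_j$ and $c_j/w_j=2^{-j}$, optimality forces
\[
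\|T\mu_{B'}-T\mu_B\|^q\le\sigma^q\log(e/a),\qquad\sigma:=\kappa\,(4\cdot2^{-j})^{1/q}.
\]
Given $\|z\|\le1$ and $\lambda>0$, choose $B'=\{i\in B:\langle z,v(i)-T\mu_B\rangle>\lambda\}$. Then $\mu_B(B')<1$, and if $\mu_B(B')>0$ the left-hand side is at least $\lambda^q$. Hence $\mu_B(B')\le e\exp(-(\lambda/\sigma)^q)$. The same holds for $-z$, so
\[
\mathrm{Var}_{\mu_B}\langle z,v\rangle\le2e\int_0^\infty2\lambda\, e^{-(\lambda/\sigma)^q}\ud\lambda=2e\,\Gamma(1+2/q)\,\sigma^2\le25\kappa^2\,2^{-2j/q}.
\]
This proves \eqref{poincare}.

\medskip
\noindent\emph{Step 3: the estimate \eqref{PF} on each level.} Let $\mu^\pm=(1\pm\beta)\mu$, and keep the chain that is optimal for $\mu$. Choose $\|z\|\le1$ with $\|\E_\mu[\beta v]\|=\E_\mu[\beta\psi]$, where $\psi:=\langle z,v\rangle$. Put $\psi_j:=\E_\mu[\psi|\Pc_j]$ and $\beta_j:=\E_\mu[\beta|\Pc_j]$. By \eqref{poincare},
\[
\E_\mu(\psi_j-\psi_{j-1})^2\le\E_\mu(\psi-\psi_{j-1})^2\le50\kappa^2\,2^{-2j/q}\qquad(1\le j\le I+1).
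\]
We have $\psi_{I+1}=\psi$ and $\E_\mu[\beta\psi_0]=0$. Using also $2^{-2j/q}/c_j=w_j$, we get
\[
\|\E_\mu[\beta v]\|^2=\Big(\sum_{j=1}^{I+1}\E_\mu[(\psi_j-\psi_{j-1})\beta_j]\Big)^2
\le50\kappa^2\Big(\sum_{j=1}^{I+1}2^{-j/q}(\E_\mu\beta_j^2)^{1/2}\Big)^2
\le50\kappa^2W\sum_{j=1}^{I+1}c_j\,\E_\mu\beta_j^2.
\]
On the other hand, the same chain is a competitor in \eqref{psi0} for $\mu^+$ and for $\mu^-$. By \eqref{fisher} and the concavity of $D$,
\[
\Psi_0(\mu)-\frac{\Psi_0(\mu^+)+\Psi_0(\mu^-)}2\ge\frac12\sum_{j=1}^{I+1}c_j\,\E_\mu\beta_j^2\ge\frac{\|T(\mu^+-\mu^-)\|^2}{400\kappa^2W}.
\]
Therefore $\Psi:=400\kappa^2W\Psi_0$ satisfies \eqref{strong}, and $\Psi\le400\kappa^2W^2$. \qed

\subsection{From the simplex to martingales: proof of Theorem \ref{mart}}

\noindent\emph{Step 1: a function on the positive cone.} Let $T,\Psi,A$ be as in Theorem \ref{concave}. For $\nu=m\mu$, with $m>0$ and $\mu\in\Delta_N$, put
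\[
g(\nu):=m\,(2A-\Psi(\mu)),\qquad\Phi(\nu):=\frac2A\,g(\nu)^2+8m^2,
\]
and let $g(0)=\Phi(0)=0$. Then $Am\le g(\nu)\le2Am$ and $0\le\Phi(\nu)\le16Am^2$.

Take a second point $\nu'=m'\mu'$, and write $\bar\nu=(\nu+\nu')/2$, $\bar m=(m+m')/2$ and $\lambda=m/(m+m')$. Lemma \ref{midpoint}, applied to $-\Psi$ and a two-valued variable, gives
\[
\frac{g(\nu)+g(\nu')}2-g(\bar\nu)=\bar m\big[\Psi(\lambda\mu+(1-\lambda)\mu')-\lambda\Psi(\mu)-(1-\lambda)\Psi(\mu')\big]\ge\frac{mm'}{2\bar m}\|T(\mu-\mu')\|^2.
\]
The corresponding difference for $g^2$ is at least $2g(\bar\nu)\ge2A\bar m$ times the left-hand side. Moreover, $\|T(\nu-\nu')\|\le\min\{m,m'\}\|T(\mu-\mu')\|+|m-m'|$. Hence
\[
\frac{\Phi(\nu)+\Phi(\nu')}2-\Phi(\bar\nu)\ge2mm'\|T(\mu-\mu')\|^2+2(m-m')^2\ge\|T(\nu-\nu')\|^2.
\]
By continuity, the inequality between the outer terms holds on all of $\R_+^N$.

Let $Y$ be square integrable with values in $\R_+^N\subset\ell_1^N$. Apply Lemma \ref{midpoint} conditionally to each step $k\ge2$ of the martingale $\E[Y|\F_k]$ and sum. Bound the first step by Jensen's inequality. This gives $\E\,Q_2(TY)^2\le9A\|Y\|_2^2$. Splitting a general $Y$ into its positive and negative parts, we obtain
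\begin{equation}\label{L2}
\|Q_2(TY)\|_2\le6\sqrt A\,\|Y\|_2\qquad\forall\,Y\in L^2(\ell_1^N).
\end{equation}
If $q<\infty$, the same telescoping based on \eqref{jensen} gives $\|Q_q(TY)\|_q\le2\kappa\|Y\|_q$.

\medskip
\noindent\emph{Step 2: proof of {\bf(i)}.} We use the extrapolation theorem for martingale transforms \cite{MT}, \cite[Section 3.5]{HNVW}, in the following form. Let $T_k:\mathbb B\to\mathbb B'$ be linear contractions between Banach spaces, and let $t_0\in(1,\infty)$ and $A_0\ge1$. Suppose that
\[
\Big\|\sum_{k=1}^lT_k(Y_k-Y_{k-1})\Big\|_{t_0}\le A_0\|Y_l\|_{t_0}\qquad(Y_0:=0)
\]
for all finite $\mathbb B$-valued martingales $(Y_k)_{k=1}^l$ in $L^{t_0}$. Then the same holds for every $t\in(1,\infty)$ in place of $t_0$, with constant $C(t,t_0)A_0$.

For $s=2$, and for $s=q<\infty$, take $\mathbb B=\ell_1^N$ and $\mathbb B'=\ell_s(\Y)$, and let $T_k$ place $Tx$ in the $k$-th coordinate. For $s=q=\infty$ use Doob's maximal inequality instead. We obtain, for all $t\in(1,\infty)$,
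\[
\|Q_2(TY)\|_t\le C(\log N)^{\frac12-\frac1q}\|Y\|_t,\qquad\|Q_q(TY)\|_t\le C\|Y\|_t.
\]
If $s\ge q$, then $Q_s\le Q_q$. If $2\le s<q$, then $Q_s\le Q_2^\vartheta Q_q^{1-\vartheta}$, where $\vartheta(\frac12-\frac1q)=\gamma$. In both cases $\|Q_s(TY)\|_t\le C(\log N)^\gamma\|Y\|_t$.

Finally, if $\xi$ takes the values $\xi_1,\dots,\xi_N$, put $Te_i=\xi_i/\|\xi_i\|$ (and $Te_i=0$ if $\xi_i=0$), and let $Y=\|\xi_i\|e_i$ on $\{\xi=\xi_i\}$. Then $\xi=TY$ and $\|Y\|_t=\|\xi\|_t$.

\medskip
\noindent\emph{Step 3: proof of {\bf(ii)}.} Put $A_1:=(\log N)^\gamma$ and $x_j:=b^{js}\Pp(E_j)$. By {\bf(i)}, $\|Q_s(\xi\one_{E_j})\|_t\le CA_1b^j\,\Pp(E_j)^{1/t}$ for $t=t_0:=(1+s)/2$ and for $t=t_1:=2s$. Given $i\in\mathbb Z$, split the bound $Q_s(\xi)\le\sum_jQ_s(\xi\one_{E_j})$ at $j=i$, and apply Markov's inequality with exponent $t_1$ to the lower part and $t_0$ to the upper part. This gives
\[
b^{is}\,\Pp\big(Q_s(\xi)>A_1b^i\big)\le C\Big(\sum_{j\le i}b^{(j-i)(1-\frac s{t_1})}x_j^{1/t_1}\Big)^{t_1}+C\Big(\sum_{j>i}b^{(j-i)(1-\frac s{t_0})}x_j^{1/t_0}\Big)^{t_0}.
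\]
Since $t_0<s<t_1$, both convolution kernels are summable. By Young's inequality, the sum over $i$ of the right-hand side is at most $C\sum_jx_j$. The claim follows, because $\E Q_s(\xi)^s\le b^sA_1^s\sum_ib^{is}\,\Pp(Q_s(\xi)>A_1b^i)$. \qed

\subsection{Harmonic measure: proof of Theorem \ref{main}}\label{sec:p3}

Let $S$ be finite, with at least two points. Put
\[
s:=\max\{2,p/\alpha\},\qquad r:=\alpha s\in[p,2],\qquad\gamma:=\max\{1/s-1/q,0\}.
\]
Then $\gamma+(r/p-1)/s=\max\{\alpha/p-1/q,0\}$.

For $j\in\mathbb Z$, choose a maximal subset of $S$ with mutual distances larger than $2^j$. Let $\rho_j$ map $S$ into this subset, with $d(\rho_jy,y)\le2^j$. Note that $\rho_j$ is the identity when $j$ is very negative. For $y_0\in S$ and $i\ge0$,
\begin{equation}\label{count}
\#\{\rho_{j-i}y:\ y\in S,\ d(y,y_0)\le2^j\}\le2^{n(i+2)}.
\end{equation}
Indeed, these points lie within distance $2^{j+1}$ of $y_0$, and a ball of radius $2^{j-i-1}$ contains at most one of them.

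\medskip
\noindent\emph{Step 1: reduction to an energy estimate.} The space of all kernels is a product of simplices, so it is compact. It therefore suffices to obtain \eqref{problem} on each finite set $U$ with $S\subset U\subset\X$. When $p=1$ we embed $U$ isometrically in a finite-dimensional $\ell_\infty$ space. Thus in all cases $U$ lies in a Banach space whose dual is $p'$-convex.

Writing $F(x)=\int f\,\ud\mu(\cdot|x)$, consider
\begin{equation}\label{energy}
\sum_{x,x'\in U}c(x,x')\Big[\|F(x)-F(x')\|^s-K^s\,d(x,x')^r\Big].
\end{equation}
This expression is convex in the kernel. It is linear in $c$, which ranges over the symmetric probability weights vanishing on the diagonal. By the minimax theorem, it suffices to find, for each $c$, a kernel with $\mu(\cdot|y)=\delta_y$ on $S$ that makes \eqref{energy} nonpositive. By continuity we may assume that $c>0$ off the diagonal.

Put $c(x)=\sum_{x'}c(x,x')$ and $c(S)=\sum_{y\in S}c(y)$. Let $(X_k)$ be the Markov chain on $U$ with transition probabilities $c(x,x')/c(x)$. We take for $\mu(\cdot|x)$ the law of the first point of $S$ visited by the chain started at $x$, time zero included.

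Now start the chain from the law $c(\cdot)/c(S)$ on $S$. Let $\tau:=\min\{k\ge1:X_k\in S\}$ and $\F_k:=\sigma(X_0,\dots,X_k)$. The time $\tau$ is integrable. An excursion $(x_0,\dots,x_l)$ has probability
\[
\frac{\prod_{k=1}^lc(x_{k-1},x_k)}{c(S)\prod_{k=1}^{l-1}c(x_k)}.
\]
Hence $(X_0,\dots,X_\tau)$ and $(X_\tau,\dots,X_0)$ have the same law. Reversing in the same way the paths from $S$ to a point $x$ shows that the expected number of $k<\tau$ with $X_k=x$ is $c(x)/c(S)$. So, for every function $G$ on $U\times U$,
\[
\sum_{x,x'}c(x,x')\,G(x,x')=c(S)\;\E\sum_{k=1}^\tau G(X_{k-1},X_k).
\]
Put $\delta:=d(X_0,X_\tau)$. It remains to prove
\begin{align}
\E\sum_{k=1}^\tau\|F(X_k)-F(X_{k-1})\|^s&\le Cn^{\gamma s}\,\E\,\delta^r,\label{target}\\
\E\,\delta^r&\le Cn^{\frac rp-1}\,\E\sum_{k=1}^\tau d(X_{k-1},X_k)^r.\label{domain}
\end{align}
We use the events $E_j:=\{2^{j-1}<\delta\le2^j\}$, which satisfy $\sum_j2^{jr}\Pp(E_j)\le4\,\E\delta^r$. Theorem \ref{mart} will be applied conditionally on $X_0$, and the resulting inequalities will then be averaged over $X_0$.

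\medskip
\noindent\emph{Step 2: proof of \eqref{target}.} Let $\xi:=f(X_\tau)-f(X_0)$. By the Markov property, $\E[\xi|\F_k]=F(X_{k\wedge\tau})-F(X_0)$ for $k\ge1$. So the left-hand side of \eqref{target} equals $\E Q_s(\xi)^s$.

We write $\xi$ as a finite sum $\sum_{i\ge0}\xi^{(i)}$. Each term vanishes where $\delta=0$, and on $E_j$ it is given by
\[
\xi^{(0)}:=f(\rho_jX_\tau)-f(X_0),\qquad\xi^{(i)}:=f(\rho_{j-i}X_\tau)-f(\rho_{j-i+1}X_\tau)\quad(i\ge1).
\]
On $E_j$ we have $\|\xi^{(i)}\|\le3\cdot2^{\alpha(j-i)}$. Given $X_0$, by \eqref{count} the variable $\xi^{(i)}$ takes at most $2^{2n(i+2)}$ values on $E_j$. Theorem \ref{mart}-{\bf(ii)} with $b=2^\alpha$ gives
\[
\|Q_s(\xi^{(i)})\|_s\le C\,2^{-\alpha i}\,(n(i+2))^\gamma\,(\E\delta^r)^{1/s}.
\]
Summing over $i$ proves \eqref{target}.

\medskip
\noindent\emph{Step 3: proof of \eqref{domain}.} For $r=1$ this is the triangle inequality, so let $r>1$. For distinct $y,y'\in S$, choose a unit functional $z(y,y')$ that norms $y'-y$, in such a way that $z(y',y)=-z(y,y')$. Define
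\[
\zeta:=2^{j(r-1)}\,z(\rho_{j-4}X_0,\rho_{j-4}X_\tau)\quad\text{on }E_j,\qquad\zeta:=0\quad\text{where }\delta=0.
\]
On $E_j$ the map $\rho_{j-4}$ moves points by at most $\delta/8$. Hence $\zeta$ is well defined and
\begin{equation}\label{norming}
\langle\zeta,X_\tau-X_0\rangle\ge\delta^r/2.
\end{equation}
Reversal of the excursion changes the sign of $\zeta$.

Let $h(x):=\sum_{x'}\frac{c(x,x')}{c(x)}(x'-x)$ be the drift of the chain, and put
\[
R:=h(X_0)+\sum_{k=1}^\tau\big(X_k-X_{k-1}-h(X_{k-1})\big).
\]
Let $R^*$ be the same expression for the reversed excursion. The drift terms cancel in the difference, so $R-R^*=2(X_\tau-X_0)$. By reversibility, $\E\langle\zeta,R^*\rangle=-\E\langle\zeta,R\rangle$. Thus $\E\langle\zeta,X_\tau-X_0\rangle=\E\langle\zeta,R\rangle$.

Put $M_0=0$ and $M_k=\E[\zeta|\F_k]$. The term $h(X_0)$ and the first summand of $R$ add up to $X_1-X_0$. For $k\ge2$, the variable $\one_{\{k\le\tau\}}(X_k-X_{k-1}-h(X_{k-1}))$ is a martingale difference, and $\one_{\{k\le\tau\}}h(X_{k-1})$ is $\F_{k-1}$-measurable. Therefore
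\[
\E\langle\zeta,R\rangle=\E\sum_{k=1}^\tau\langle M_k-M_{k-1},X_k-X_{k-1}\rangle\le\|Q_{r'}(\zeta)\|_{r'}\Big(\E\sum_{k=1}^\tau d(X_{k-1},X_k)^r\Big)^{1/r}.
\]
We have $2\le r'\le p'$. Given $X_0$, by \eqref{count} the variable $\zeta$ takes at most $2^{6n}$ values on each $E_j$. Theorem \ref{mart}-{\bf(ii)}, applied in the dual space with $b=2^{r-1}$, gives
\[
\|Q_{r'}(\zeta)\|_{r'}\le Cn^{\frac1{r'}-\frac1{p'}}(\E\delta^r)^{1/r'}=Cn^{\frac1p-\frac1r}(\E\delta^r)^{1/r'}.
\]
Together with \eqref{norming}, this proves \eqref{domain}, and hence {\bf(i)}.

\medskip
\noindent\emph{Step 4: proof of {\bf(ii)}.} Fix $y_0\in S$. Every finite subset $S'\ni y_0$ of $S$ has doubling dimension at most $2n$. So {\bf(i)} provides an extension $F_{S'}$ of $f|_{S'}$, with H\"older constant independent of $S'$. These maps agree at $y_0$ and are therefore pointwise bounded. As $q<\infty$, the space $\Y$ is reflexive, and the net $(F_{S'})$ has a cluster point for pointwise weak convergence. This cluster point extends $f$, and it satisfies the same H\"older bound because the norm is weakly lower semicontinuous. \qed

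\subsection{Iterated products of graphs: proof of Theorem \ref{counter}}

An edge $e$ of an oriented graph goes from $e^-$ to $e^+$. The graph is \emph{balanced} if each vertex $y$ has equal and positive in- and out-degree, which we denote by $\deg y$. A \emph{circulation} is a real function on the edges whose inflow equals its outflow at every vertex. The symbol $\av$ denotes the uniform average over edges.

For an integer $m\ge2$, let $\Gamma$, $u^i$, $h^i$ and $C_0$ be as in Lemma \ref{gadget}, and put $a:=3\sqrt{C_0\log m}\ge1$. We fix $m$ so large that
\begin{equation}\label{choice}
\frac{\sqrt m}{2a}\ge m^{\frac{1-\varepsilon}2}.
\end{equation}
The idea is to take a product of $m$ copies of a graph and to run through it a much finer graph. The new edges are shorter than the product metric suggests, by the factor $\sqrt m/a$. No long path can profit from this, but the Dirichlet energy does.

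\medskip
\noindent\emph{Step 1: the construction.} Fix $J\ge1$ and put $H:=m^J$. Choose an integer $L$ such that $\Lambda:=L/a\ge(100mH)^2$, and let $\ell_j:=\frac\pi2\Lambda^{-j}$.

For $0\le j\le J$ we construct a finite balanced graph $G_j$ without loops, and a metric $d_j$ on its vertex set $V_j$. Distinct vertices will be at distance at least $\ell_j$, with equality for adjacent vertices. We let $\mathcal G_j$ be the metric space obtained from $(V_j,d_j)$ by gluing in an interval of length $\ell_j$ for each edge, and we denote its metric again by $d_j$.

The graph $G_0$ is the oriented $4$-cycle, and $\mathcal G_0$ is the circle $\R/2\pi\mathbb Z$. Given $G_j$, let $G_j'$ be obtained by cutting each edge into $L$ equal edges with the same orientation. Its vertex set $V_j'$ is a subset of $\mathcal G_j$. Put
\[
V_{j+1}:=(V_j')^m\times V(\Gamma).
\]
For each edge $e$ of $\Gamma$ and each $m$-tuple $(e_1,\dots,e_m)$ of edges of $G_j'$, the graph $G_{j+1}$ has one edge. It goes from $(y,e^-)$ to $(y',e^+)$, where
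\[
(y_i,y_i')=(e_i^-,e_i^+)\ \text{ if }u^i(e)=1,\qquad(y_i,y_i')=(e_i^+,e_i^-)\ \text{ if }u^i(e)=-1.
\]
The in- and out-degree of a vertex $(y,\omega)$ both equal $2\prod_i\deg y_i$. So $G_{j+1}$ is balanced.

Let $D$ be the $\ell_2$-product metric on $\mathcal G_j^m$. We define $d_{j+1}$ as the least total cost of a sequence of moves of two kinds:
\begin{itemize}
\item crossing an edge of $G_{j+1}$ in either direction, at cost $\ell_{j+1}$;
\item jumping from any $(y,\omega)$ to any $(y',\omega')$, at cost $D(y,y')+m\ell_{j+1}$.
\end{itemize}
Every move costs at least $\ell_{j+1}$, so $d_{j+1}$ has the required properties.

\medskip
\noindent\emph{Step 2: comparison of the metrics.} Consider at most $m$ consecutive edge moves in $G_{j+1}$. They project to a walk in $\Gamma$, with signed sums $\Sigma^i_t$ as in Lemma \ref{gadget}. The coordinate $y_i$ performs a walk in $G_j'$, which follows the orientation exactly when $\Sigma_t^i$ increases.

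Since $m<L$, this walk meets at most one vertex of $V_j$. It stays on a single edge of $\mathcal G_j$ up to its first visit to that vertex, and again from its last visit on. Whether or not there is a visit, $y_i$ is therefore displaced by at most $3(\ell_j/L)\max_t|\Sigma_t^i|$. By Lemma \ref{gadget}-(b), the total $D$-displacement is at most $am\ell_j/L=m\ell_{j+1}$.

It follows that a run of $t$ edge moves produces a $D$-displacement of at most $(t+m)\ell_{j+1}$. In any sequence of moves, the number of runs exceeds the number of jumps by at most one, and each jump pays a surcharge $m\ell_{j+1}$. Comparing also with a single jump, we get
\[
\big|d_{j+1}((y,\omega),(y',\omega'))-D(y,y')\big|\le m\ell_{j+1}.
\]
Extend the projection $(y,\omega)\mapsto y$ linearly along the edges to a map $P:\mathcal G_{j+1}\to\mathcal G_j^m$. Its speed along an edge is $\sqrt m/a\le\sqrt m$. Since distinct vertices are at distance at least $\ell_{j+1}$, we find for $x,x'\in\mathcal G_{j+1}$
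\begin{equation}\label{onelevel}
D(Px,Px')\le(m+1)\,d_{j+1}(x,x'),\qquad|d_{j+1}(x,x')-D(Px,Px')|\le3m\ell_{j+1}.
\end{equation}

Iterating these projections factor by factor gives maps $\mathcal G_J\to\mathcal G_j^{m^{J-j}}$. Let $D_j$ be the pull-back of the $\ell_2$-product metric, so that $D_J=d_J$. By \eqref{onelevel}, for $0\le j<J$,
\begin{equation}\label{levels}
D_j\le(m+1)D_{j+1},\qquad|d_J-D_j|\le6m\sqrt H\,\ell_{j+1}.
\end{equation}

\medskip
\noindent\emph{Step 3: circulations.} The iterated projection of $\mathcal G_j$ onto a product of circles has coordinates $\vartheta_\iota:\mathcal G_j\to\R/2\pi\mathbb Z$, $1\le\iota\le m^j$. They vary linearly along each edge $e$, with a real increment $\eta_\iota(e)=\pm\frac\pi2L^{-j}$. We claim that there are circulations $w_\iota$ on $G_j$ such that
\begin{equation}\label{flows}
\av(w_\iota\eta_\iota)=\frac\pi2L^{-j}\av(w_\iota^2),\qquad\sum_\iota\av(w_\iota^2)\ge(m/4)^j.
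\end{equation}
For $j=0$ take $w=1$. For the induction step, let $\hat e_i$ be the edge of $G_j$ that contains $e_i$. The coordinates on $\mathcal G_{j+1}$ are indexed by pairs $(i,\iota)$, and their increments are $u^i(e)\,\eta_\iota(\hat e_i)/L$. Define
\[
w_{(i,\iota)}(e_1,\dots,e_m,e):=h^i(e)\,w_\iota(\hat e_i).
\]
Fix a vertex $(y,\omega)$ and an edge $e$ of $\Gamma$ at $\omega$. The admissible edges $e_i$ are either all the out-edges or all the in-edges of $y_i$. Since $w_\iota$ is a circulation, the sum of $w_\iota(\hat e_i)$ over them is the same in the two cases. The number of choices of the other edges is $\prod_{l\ne i}\deg y_l$, whatever $e$ is. So the divergence of $w_{(i,\iota)}$ at $(y,\omega)$ is a multiple of the divergence of $h^i$ at $\omega$, which is zero. The averages over the edges of $G_{j+1}$ factorize, and \eqref{flows} at level $j+1$ follows from Lemma \ref{gadget}-(a).

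\medskip
\noindent\emph{Step 4: a map with no good extension.} Let $\rho:=1/(10\sqrt H)$. By \eqref{levels} and the choice of $\Lambda$, we have $|d_J-D_0|\le\rho/2$. Let $S_J\subset V_J$ be a maximal set with mutual $D_0$-distances larger than $\rho$. Cutting the torus into cubes of side at most $1/(10H)$ shows that $|S_J|\le(64H)^H$. The map
\[
f:=(e^{\mathrm i\vartheta_\iota})_{\iota=1}^H:V_J\to\mathbb C^H\subset\ell_2
\]
is $1$-Lipschitz for $D_0$. Hence its restriction to $S_J$ is $2$-Lipschitz for $d_J$.

Let $F:V_J\to\ell_2$ be a $K$-Lipschitz extension of this restriction. We claim that
\begin{equation}\label{lower}
K\ge\tfrac13H^{\frac{1-\varepsilon}2}.
\end{equation}
We may assume that $K\le\sqrt H$ and, after an orthogonal projection, that $F$ takes values in $\mathbb C^H$. Every vertex has a point of $S_J$ within $D_0$-distance $\rho$, hence within $d_J$-distance $3\rho/2$. So $|F-f|\le(3K/2+1)\rho\le1/4$ on $V_J$, and we can write
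\[
F_\iota=|F_\iota|\,e^{\mathrm i(\vartheta_\iota+\psi_\iota)},\qquad|F_\iota|\ge3/4,\qquad|\psi_\iota|\le\pi/6.
\]
For an edge $e$, put $\tilde\eta_\iota(e):=\eta_\iota(e)+\psi_\iota(e^+)-\psi_\iota(e^-)\in(-\pi,\pi)$. Then
\[
|F_\iota(e^+)-F_\iota(e^-)|\ge\tfrac32\,|\sin(\tilde\eta_\iota(e)/2)|\ge|\tilde\eta_\iota(e)|/3,
\]
so that $\sum_\iota\tilde\eta_\iota(e)^2\le9K^2\ell_J^2$. Circulations are orthogonal to gradients. With $\mathcal E:=\sum_\iota\av(w_\iota^2)$, we therefore get
\[
\frac\pi2L^{-J}\mathcal E=\sum_\iota\av(w_\iota\tilde\eta_\iota)\le3K\ell_J\sqrt{\mathcal E}.
\]
Since $\ell_J=\frac\pi2a^JL^{-J}$, this gives $K\ge\frac13(\sqrt m/(2a))^J$ by \eqref{flows}. Now \eqref{lower} follows from \eqref{choice}.

\medskip
\noindent\emph{Step 5: embedding the snowflakes.} In this step $C_m$ denotes constants depending only on $m$. Apply the map of Lemma \ref{local} to each factor of $\mathcal G_j^{m^{J-j}}$, and let $T_j$ be the pull-back to $V_J$ of the resulting Hilbert distance. Put $T_{-1}=D_{-1}=0$. By Lemma \ref{local},
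\begin{equation}\label{TD}
T_j\le2D_j,\qquad D_j\le4T_j\ \text{ whenever }D_j\le\ell_j,\qquad D_j\le D_{j-1}+12m\,T_j.
\end{equation}
For the last inequality, note that $d_j\le D\circ P+3m\min\{d_j,\ell_j\}$ on each factor, by \eqref{onelevel}. For $j=0$ we use $d_0\le2\ell_0$ instead. The function $R_j:=(T_j^2+T_{j-1}^2)^{1/2}$ is again a Hilbertian pseudo-metric, and $R_j\le C_mD_j$.

For $\lambda>0$, let $j(\lambda)$ be the least $j<J$ with $\lambda\ge\ell_j/\sqrt\Lambda$, and let $j(\lambda)=J$ if there is none. Fix two distinct points of $V_J$, at distance $d$, and let $j=j(d)$. All pseudo-metrics below are evaluated at this pair.

If $j<J$, then $d\ge\sqrt\Lambda\,\ell_{j+1}$, and \eqref{levels} gives $d/2\le D_j\le2d$. This is trivial if $j=J$. If $j\ge1$, then $D_{j-1}\le2(m+1)d\le\ell_{j-1}$. So \eqref{TD} yields in all cases
\begin{equation}\label{below}
d\le C_mR_{j(d)}.
\end{equation}
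Next let $\lambda\ge d$ and $i=j(\lambda)\le j$. By \eqref{levels}, $R_i\le C_m(m+1)^{j-i}d$. If $i<j$, then $\lambda/d\ge\Lambda^{j-1-i}$. Since $\Lambda\ge(m+1)^J$, we obtain
\begin{equation}\label{above}
R_{j(\lambda)}\le C_m\,d\,(\lambda/d)^{1/J}\qquad(\lambda\ge d).
\end{equation}

Fix $\theta\in(0,1)$ and suppose that $1/J\le(1-\theta)/2$. By Schoenberg's theorem \cite{Sch}, the kernel
\[
\mathcal K:=\int_0^\infty\lambda^{2\theta-1}\Big(1-\exp\big(-R_{j(\lambda)}^2/\lambda^2\big)\Big)\,\ud\lambda
\]
is the square of a Hilbert distance on $V_J$. Splitting the integral at $\lambda=d$ and using \eqref{above} gives $\mathcal K\le C(m,\theta)\,d^{2\theta}$. Since $\Lambda>4$, the function $j(\cdot)$ is constant on at least one of the intervals $[d/2,d]$ and $[d,2d]$. So \eqref{below} gives $\mathcal K\ge d^{2\theta}/C(m,\theta)$.

Only finitely many values of $J$ were excluded, and each $V_J$ is finite. Hence the spaces $(V_J,d_J^\theta)$, $J\ge1$, embed in $\ell_2$ with distortion bounded independently of $J$.

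\medskip
\noindent\emph{Step 6: conclusion.} Rescale each $(V_J,d_J)$ to have diameter $1$. Let $\X$ be their disjoint union, with distance $1$ between points of different pieces. Embed the snowflakes of the pieces in mutually orthogonal subspaces, with uniform bi-Lipschitz bounds and with $0$ in each image. Then translate each image by its own unit vector, orthogonal to all the rest. This is a bi-Lipschitz embedding of $(\X,d^\theta)$ into $\ell_2$. Since $\ell_2$ has Markov type $2$ \cite{Ball}, the space $\X$ has Markov type $2\theta$. This proves {\bf(i)}.

By Step 4, $e_N(\X,\ell_2)\ge H^{(1-\varepsilon)/2}/6$ whenever $H=m^J$ and $N\ge(64H)^H$. For the largest such $H$ we have $\log N\le mH\log(64mH)$, which gives {\bf(ii)} for large $N$. For the remaining values of $N$ we use $e_N\ge1$. \qed

\section{Appendix}

\subsection{From midpoints to expectations}

The following observation is standard; compare \cite{Ball}.

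\begin{lemma}\label{midpoint}
Let $\Phi$ be continuous on a closed convex subset of a finite-dimensional space, let $T$ be a linear map into a normed space, and let $s\ge1$. Suppose that
\[
\frac{\Phi(x)+\Phi(x')}2-\Phi\Big(\frac{x+x'}2\Big)\ge\|T(x-x')\|^s\qquad\text{for all }x,x'.
\]
Then $\E\Phi(Y)-\Phi(\E Y)\ge2\,\E\|T(Y-\E Y)\|^s$ whenever $Y$ and $\Phi(Y)$ are integrable.
\end{lemma}

\begin{proof}
The function $\Phi$ is convex. Take $x=Y$ and $x'=\E Y$, and integrate. By Jensen's inequality, $\E\Phi((Y+\E Y)/2)\ge\Phi(\E Y)$, and the claim follows.
\end{proof}

\subsection{A labelled graph of large girth}

\begin{lemma}\label{gadget}
There is a universal constant $C_0\ge1$ with the following property. For every $m\ge2$ there exist a finite oriented graph $\Gamma$ without loops, with all in- and out-degrees equal to $2$, functions $u^1,\dots,u^m:E(\Gamma)\to\{\pm1\}$, and circulations $h^1,\dots,h^m$ on $\Gamma$, such that:
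\begin{itemize}
\item[(a)] $\av(h^iu^i)=\av((h^i)^2)$ for every $i$, and $\sum_i\av((h^i)^2)\ge m/4$.
\item[(b)] Consider any walk with at most $m$ steps, in which edges may be crossed in either direction. Let $\Sigma^i_t$ be the sum of $u^i$ over its first $t$ steps, with the sign reversed on backward crossings. Then $\sum_i\max_t|\Sigma_t^i|^2\le C_0m^2\log m$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite{ES}, there is a $4$-regular graph of girth larger than $m$ with at most $4\cdot3^m$ vertices. Give it an Eulerian orientation. Let the $u^i(e)$ be independent uniform signs, and let $h^i$ be the orthogonal projection of $u^i$ onto the space of circulations. The identity in (a) is then automatic.

The space of circulations has dimension at least $|E(\Gamma)|-|V(\Gamma)|=|E(\Gamma)|/2$. So the sum in (a) has mean at least $m/2$. It is at most $m$, and therefore it is at least $m/4$ with probability at least $1/3$.

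For (b) it suffices to consider walks with exactly $m$ steps, of which there are at most $4\cdot12^m$. Erasing backtracks does not change $\Sigma^i_t$, and by the girth condition it leaves a simple path. Thus $\Sigma_t^i$ is a sum of at most $m$ independent signs, and $\E\exp((\Sigma^i_t)^2/(4m))\le\sqrt2$. By independence in $i$,
\[
\E\exp\Big(\frac1{4m}\sum_i\max_t|\Sigma^i_t|^2\Big)\le(\sqrt2\,m)^m.
\]
So (b) fails with probability at most $4\,(12\sqrt2\,m)^m\,m^{-C_0m/4}$. This is less than $1/3$ when $C_0$ is large.
\end{proof}

\subsection{A local embedding of metric graphs}

\begin{lemma}\label{local}
Let $(V,E)$ be a finite graph without loops or isolated vertices. Let $d$ be a metric on $V$ for which distinct vertices are at distance at least $\ell$, with equality for adjacent vertices. Let $(\mathcal G,d)$ be obtained by gluing in an interval of length $\ell$ for each edge. Then there is a map $\varphi:\mathcal G\to\ell_2(V\sqcup E)$ such that
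\[
\tfrac14\min\{d(x,x'),\ell\}\le\|\varphi(x)-\varphi(x')\|\le2\,d(x,x').
\]
\end{lemma}

\begin{proof}
If $x$ lies on an edge $e$ with endpoints $y,y'$, at distance $t$ from $y$ along $e$, put
\[
\varphi(x):=(\ell-t)\one_y+t\,\one_{y'}+\min\{t,\ell-t\}\one_e.
\]
This map is $\sqrt3$-Lipschitz along edges and $\sqrt2$-Lipschitz on $V$, which gives the upper bound.

The lower bound is clear when $x$ and $x'$ lie on a common edge. Otherwise, let $y,y'$ be their nearest endpoints along their edges, at distances $t,t'\le\ell/2$. The edge coordinates give $\|\varphi(x)-\varphi(x')\|\ge\max\{t,t'\}$. This suffices if $y=y'$, since then $d(x,x')\le t+t'$. It also suffices if $\max\{t,t'\}\ge\ell/4$. In the remaining case, the $y$-coordinates of $\varphi(x)$ and $\varphi(x')$ differ by at least $\ell/2$.
\end{proof}

\end{document}
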